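\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\bbc}{{\mathbb C}}
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\bbz}{{\mathbb Z}}

\begin{document}

\title{Aspherical integral homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we construct closed aspherical manifolds with the integral homology of the $n$-sphere in all dimensions $n\not\equiv 2 \pmod 4$. By a theorem of Kan and Thurston \cite{KT76}, every connected space has the homology of an aspherical one. The analogous statement for closed manifolds fails for $S^2$, and it has been an open problem to decide for which spheres it holds.

Apart from the circle, the examples known to us lie in two dimensions. In dimension $3$ there are many, among them the Brieskorn manifolds $\Sigma(p,q,r)$ with pairwise coprime exponents and $\frac1p+\frac1q+\frac1r<1$ \cite{Mil75}. In dimension $4$ the question was raised by Thurston, and it is Problem 4.17 of Kirby's list \cite{Kir97}. Luo \cite{Luo88} found aspherical rational homology $4$-spheres. Ratcliffe and Tschantz \cite{RT05} then obtained infinitely many integral ones by Dehn filling a particular hyperbolic $4$-manifold. Their theorem is the closest earlier result.

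Above dimension $4$ we know only of rational examples, such as the flat manifolds of Szczepa\'nski \cite{Szc83} in odd dimensions. The hyperbolization procedures of Gromov \cite{Gro87} and of Davis and Januszkiewicz \cite{DJ91} give aspherical manifolds that map with degree one onto any sphere, but they enlarge the homology. Our main result is the following.

\begin{thm}\label{thm1}
Let $n\geq 4$ with $n\not\equiv 2\pmod 4$, and let $\Gamma$ be a finitely generated perfect group. There is a smooth closed aspherical $n$-manifold $M$ with $H_*(M,\bbz)\cong H_*(S^n,\bbz)$ whose fundamental group maps onto $\Gamma$. In particular, in each of these dimensions there are infinitely many homotopy types of aspherical integral homology spheres.
\end{thm}

The condition on $\Gamma$ is clearly necessary. As for the condition on $n$, the conjecture of Hopf and Thurston (see \cite{Dav08}) predicts that $(-1)^m\chi(M)\geq 0$ for every closed aspherical $2m$-manifold $M$. An aspherical homology sphere of dimension $4k+2$ has $\chi=2$ and would be a counterexample. We do not decide the dimensions $6,10,14,\dots$. Theorem \ref{thm1} covers every dimension $n\geq4$ that the conjecture allows.

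All of our examples are assembled from two manifolds of dimensions $4$ and $5$, which we construct first.

\begin{thm}\label{thm2}
There is an aspherical integral homology $3$-sphere $\Sigma$ with the following two properties.
\begin{enumerate}
\item $\Sigma$ bounds a compact aspherical acyclic $4$-manifold $W$, and $\pi_1(\Sigma)\to\pi_1(W)$ is injective.
\item $\Sigma\times S^1$ bounds a compact aspherical $5$-manifold $V$, the homomorphism $\pi_1(\Sigma\times S^1)\to\pi_1(V)$ is injective, and the projection $\Sigma\times S^1\to\Sigma$ extends to a map $V\to\Sigma$ that induces an isomorphism on integral homology.
\end{enumerate}
\end{thm}

The idea that controls the homology is taken from Boyer and Galicki \cite{BG06}. They consider the cyclic branched covers $z_0^k+f=0$ of a sphere, with $k$ prime to the degree of $f$. The coprimality leaves the monodromy with no invariant vector, so the cover has the rational homology of the sphere although its geometry is quite different. They use this freedom to produce Einstein metrics, and we use it to produce fundamental group. We take branched covers of products $E\times D^2$, and we use two coprime exponents, as in Brieskorn's criterion \cite{Bri66}, so that no torsion appears. We make no claim about the curvature of the resulting manifolds.

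\section{Branched Covers}\label{branched}

Manifolds are smooth and compact, but need not be connected, and corners are rounded without comment. Homology has integer coefficients, and a \emph{homology equivalence} is a map inducing an isomorphism on homology. A space is \emph{aspherical} if each of its components is. A subspace is \emph{incompressible} if its inclusion is injective on $\pi_1$ at every base point. We write $DA$ for the double of a manifold $A$ along its boundary.

\begin{defn}
A \emph{block} is an aspherical manifold whose boundary is aspherical and incompressible. A \emph{plug} for a closed aspherical manifold $E$ is a block $U$ with $\partial U=E\times S^1$, such that the projection $E\times S^1\to E$ extends to a homology equivalence $U\to E$.
\end{defn}

Since $D^2$ is contractible, the second projection $\partial U\to S^1$ extends to a map $U\to D^2$. So a plug has a homology equivalence $U\to E\times D^2$ that is the identity on the boundary. We shall use the following two consequences repeatedly.
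\begin{enumerate}
\item[(P1)] Suppose that a manifold $X$ is obtained by attaching $E\times D^2$ to another manifold along all or part of $E\times S^1$. If $X'$ is obtained by attaching a plug for $E$ in the same way, then there is a homology equivalence $X'\to X$. This follows from the Mayer--Vietoris sequence and the five lemma.
\item[(P2)] If $U$ is a plug for $E$ and $G$ is closed and aspherical, then $G\times U$ is a plug for $G\times E$, by the K\"unneth theorem. A disjoint union of plugs is a plug for the disjoint union.
\end{enumerate}

Let $G$ be a closed aspherical manifold, and let $\psi$ be a diffeomorphism of $G$ with $\psi^m=\mathrm{id}$. Consider the mapping torus
$$E=G\times[0,1]\,/\,(g,1)\sim(\psi(g),0)$$
and the function $\theta:E\to S^1\subset\bbc$ given by $\theta(g,t)=e^{2\pi i t}$. For distinct primes $p,q$ put
$$U_{p,q}=\{(x,z,w)\in E\times\bbc^2 : z^p+w^q=\theta(x),\ |w|\leq 2\}.$$
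This is the $p$-fold cyclic cover of $E\times\{|w|\leq2\}$ branched over the submanifold $w^q=\theta(x)$.

\begin{prop}\label{coverprop}
If neither $p$ nor $q$ divides $m$, then $U_{p,q}$ is a plug for $E$.
\end{prop}

\begin{proof}
Let $F=\{z^p+w^q=1,\ |w|\leq 2\}$, and define $\varphi:F\to F$ by $\varphi(z,w)=(e^{2\pi i/p}z,e^{2\pi i/q}w)$. The substitution
$$(g,t,z,w)\mapsto (g,t,e^{-2\pi it/p}z,e^{-2\pi it/q}w)$$
identifies $U=U_{p,q}$ with the mapping torus of $\psi\times\varphi$ on $G\times F$. In particular, $U\to E$ is a fibre bundle with fibre $F$.

On $\partial U$ we have $|\theta(x) w^{-q}|<1$. So we can write $z=u\,(1-\theta(x)w^{-q})^{1/p}$, using the principal branch, and the equation becomes $u^p+w^q=0$. The set $\{u^p+w^q=0,\ |w|=2\}$ is a single circle because $\gcd(p,q)=1$. Hence $\partial U=E\times S^1$, compatibly with the projection to $E$.

The surface $F$ is connected and has Euler characteristic $1-(p-1)(q-1)<0$. Thus $F$ is aspherical and $\partial F$ is incompressible in $F$. Since $E$ is aspherical, the homotopy sequences of the bundles $\partial U\to E$ and $U\to E$ show that $U$ is a block.

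It remains to show that $U\to E$ is a homology equivalence. The surface $F$ is a deformation retract of the affine curve $z^p+w^q=1$. By the theorem of Pham and Brieskorn \cite[Theorem 9.1]{Mil68}, the eigenvalues of $\varphi_*$ on the free abelian group $H_1(F)$ are the products $\xi\eta$ with $\xi^p=\eta^q=1$ and $\xi,\eta\neq1$, each taken once. These are exactly the primitive $pq$-th roots of unity. As $\gcd(m,pq)=1$, the characteristic polynomial of $\varphi_*^m$ is also the cyclotomic polynomial $\Phi_{pq}$. Therefore
\begin{equation}\label{unit}
\det(1-\varphi_*^m)=\Phi_{pq}(1)=1 .
\end{equation}
The map $H_j(G\times F)\to H_j(G)$ is onto, with kernel $H_{j-1}(G)\otimes H_1(F)$. The monodromy acts on this kernel by $h=\psi_*\otimes\varphi_*$. By (\ref{unit}) the endomorphism $1-h^m=1\otimes(1-\varphi_*^m)$ is bijective, and hence so is its factor $1-h$. A comparison of the Wang sequences of $U$ and $E$ completes the proof.
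\end{proof}

With a single exponent $p$ the number $\Phi_{pq}(1)$ in (\ref{unit}) would be replaced by $\Phi_p(1)=p$. This is the origin of the torsion in the examples of \cite{BG06}.

\begin{exmp}\label{trefoil}
Let $G$ be a point and $(p,q)=(2,3)$. We obtain a plug $K$ for the circle, namely the exterior of the trefoil knot. We call the second factor of $\partial K=S^1\times S^1$ the \emph{longitude}; it is null-homologous in $K$.

The manifold $K$ is the mapping torus of a diffeomorphism of order $6$ of a once-punctured torus. So $DK$ is the mapping torus of a diffeomorphism of order $6$ of a closed surface of genus $2$. Applying Proposition \ref{coverprop} again, now with $m=6$ and $(p,q)=(5,7)$, we see that $DK$ has a plug.
\end{exmp}

The group $\Gamma$ of Theorem \ref{thm1} enters through another plug for the circle.

\begin{lem}\label{Llem}
Let $\Gamma$ be a finitely generated perfect group. There is a connected plug $L$ for $S^1$ with an epimorphism $\pi_1(L)\to\Gamma$ that is trivial on $\pi_1(\partial L)$.
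\end{lem}

\begin{proof}
Let $x_1,\dots,x_s$ generate $\Gamma$. As $\Gamma$ is perfect, it satisfies relations $x_i=v_i(x_1,\dots,x_s)$, where each $v_i$ is a product of commutators. Form an orientable $4$-dimensional handlebody $B$ with one $0$-handle, $s$ handles of index $1$, and $s$ handles of index $2$ attached along the words $x_iv_i^{-1}$. Then $B$ is acyclic, so $Y=\partial B$ is a homology $3$-sphere. The dual handles have index at least $2$, so there are epimorphisms $\pi_1(Y)\to\pi_1(B)\to\Gamma$.

By a theorem of Myers \cite{Mye93}, every knot in a closed connected $3$-manifold is homotopic to a knot whose exterior is irreducible and has incompressible boundary. Apply this to an unknot in $Y$, and let $L$ be the resulting exterior. By the sphere theorem $L$ is aspherical, so it is a block. By Alexander duality it is a homology circle.

Write $\partial L=S^1\times S^1$, with the meridian as first factor and the null-homologous longitude as second factor. A generator of $H^1(L)$ is represented by a homology equivalence $L\to S^1$ extending the first projection. So $L$ is a plug. Finally, $\pi_1(L)\to\pi_1(Y)$ is onto and kills the meridian. It also kills the longitude, since the knot is null-homotopic.
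\end{proof}

From now on we fix $\Gamma$ and $L$.

\section{Aspherical manifolds and incompressible boundaries}\label{gluing}

We begin with the standard facts about graphs of spaces, in the form in which we need them. Homotopies of paths fix the end points.

\begin{lem}\label{gluelem}
Let a manifold $X$ be the union of two codimension zero submanifolds $X_1,X_2$ that meet along a properly embedded hypersurface $S$. Suppose that $X_1$, $X_2$ and $S$ are aspherical, and that $S$ is incompressible in $X_1$ and in $X_2$.
\begin{enumerate}
\item[(a)] $X$ is aspherical, and $X_1$ and $X_2$ are incompressible in $X$.
\item[(b)] Let $Y$ be a union of components of $\partial X$, and put $Y_i=Y\cap X_i$. Suppose that for $i=1,2$ the subspace $Y_i$ is incompressible in $X_i$, and that the following holds.
\begin{enumerate}
\item[$(*)$] If a path in $Y_i$ with end points on $Y\cap S$ is homotopic in $X_i$ to a path in $S$, then it is homotopic in $Y_i$ to a path in $Y\cap S$.
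\end{enumerate}
Then $Y$ is incompressible in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $X$ is connected. Its universal cover is a union of copies of the universal covers of the components of $X_1$ and $X_2$. These are glued along copies of the universal covers of the components of $S$, in the pattern of a tree \cite{SW79,Ser80}. This gives (a), which is due to J.~H.~C.~Whitehead.

For (b), let $\gamma$ be an essential loop in $Y$. After a free homotopy in $Y$, it is transverse to $Y\cap S$ and crosses it as few times as possible. If there is no crossing, then $\gamma$ lies in some $Y_i$. It is then essential in $X_i$, and so in $X$.

Otherwise $\gamma$ is a concatenation of paths lying alternately in $Y_1$ and $Y_2$. By minimality none of them is homotopic in its $Y_i$ to a path in $Y\cap S$. By $(*)$ none of them is homotopic in its $X_i$ to a path in $S$. Hence a lift of $\gamma$ to the universal cover of $X$ traces a path without backtracking in the tree, and so it cannot close up.
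\end{proof}

In particular, the double of a block is a closed aspherical manifold.

The next result makes a boundary incompressible without changing the homology. It is modelled on Gromov's construction of a hyperbolized cell (\cite{Gro87}; see also \cite{DJ91}). There a handle is added along a hypersurface of the boundary; here a plug takes the place of the handle.

\begin{prop}\label{bdryprop}
Let $X$ be an aspherical manifold with $\partial X=A_1\cup_E A_2$, where $A_1$ and $A_2$ are blocks with common boundary $E$ and each of them is incompressible in $X$. Let $U$ be a plug for $E$. Then there is a block $X'$, containing $U$, such that $\partial X'\cong\partial X$ and $H_*(X')\cong H_*(X)$.
\end{prop}

\begin{proof}
Write $S^1$ as the union of two closed arcs $J$ and $J'$ with the same end points. Using a bicollar of $E$, write
$$\partial X=A_1\cup (E\times J)\cup A_2 .$$
Let $X'$ be obtained by gluing $U$ to $X$ along $S=E\times J$. Then
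$$\partial X'=A_1\cup(E\times J')\cup A_2\cong\partial X,$$
and this manifold is aspherical by Lemma \ref{gluelem}(a). Gluing on $E\times D^2$ in place of $U$ would not change the homotopy type of $X$. So $H_*(X')\cong H_*(X)$ by (P1).

The hypersurface $S$ is incompressible in $U$. It is incompressible in $X$ because $E$ is incompressible in $A_1$ and $A_1$ is incompressible in $X$. Thus $X'$ is aspherical.

We apply Lemma \ref{gluelem}(b) with $X_1=X$, $X_2=U$ and $Y=\partial X'$. Here $Y_1=A_1\sqcup A_2$ and $Y_2=E\times J'$, and these are incompressible in $X_1$ and $X_2$ respectively. It remains to verify $(*)$.

Let $\gamma$ be a path in $A_j$ with end points on $\partial A_j$, and suppose that it is homotopic in $X$ to a path in $E\times J$. Since $E\times J$ deformation retracts to $\partial A_j$, the path $\gamma$ is homotopic in $X$ to a path $\delta$ in $\partial A_j$. The loop $\gamma\delta^{-1}$ lies in $A_j$ and is trivial in $X$. Hence it is trivial in $A_j$, as required.

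Now let $\gamma$ be a path in $E\times J'$ with end points on $E\times\partial J'$. If they lie over the same end of $J'$, then $\gamma$ is homotopic in $E\times J'$ to a path in $E\times\partial J'$. If they lie over different ends, then closing $\gamma$ by any path in $E\times J$ gives a loop of degree $\pm1$ over $S^1$. This loop is essential in $\partial U$, and hence in $U$. So $\gamma$ is not homotopic in $U$ to a path in $S$.
\end{proof}

Proposition \ref{coverprop} applies only to manifolds that fibre over the circle, and a homology sphere of dimension greater than one does not. The following result removes this restriction.

\begin{prop}\label{claspprop}
Let $E=A_1\cup_T A_2$ be a closed manifold, where $A_1$ and $A_2$ are blocks with common boundary $T$. Suppose that $U_1$ and $U_2$ are plugs for $DA_1$ and $DA_2$. Then $E$ has a plug that contains $U_1$ and $U_2$.
\end{prop}

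\begin{proof}
\emph{Step 1: the clasp.} In $D^2\times[-1,1]$ take two disjoint properly embedded arcs $\alpha_1$ and $\alpha_2$ forming the standard clasp. Thus both ends of $\alpha_1$ lie on $D^2\times\{-1\}$, and both ends of $\alpha_2$ lie on $D^2\times\{1\}$. The diagram has two crossings: $\alpha_1$ passes over $\alpha_2$ at one of them and under $\alpha_2$ at the other.

Let $N$ be the complement of open tubular neighbourhoods of the two arcs. Let $P_1$ and $P_2$ be the pairs of pants in which $N$ meets $D^2\times\{-1\}$ and $D^2\times\{1\}$. Let $R_i\subset\partial N$ be the annulus surrounding $\alpha_i$, so that $\partial R_i\subset \partial P_i$.

The manifold $N\subset\bbr^3$ has connected boundary. It is therefore irreducible, and aspherical by the sphere theorem. The Wirtinger presentation shows that $\pi_1(N)$ is free on a meridian $a$ of $\alpha_1$ and a meridian $b$ of $\alpha_2$. With suitable orientations, the image of $\pi_1(P_1)$ is generated by $a$ and $bab^{-1}$. These elements generate a free group of rank two, so $P_1$ is incompressible in $N$. The annulus $R_1$ is incompressible as well, since $a$ has infinite order.

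Every loop in $P_1$ has exponent sum zero in $b$. On the other hand, take a path in $R_1$ that joins the two boundary circles of $R_1$, and close it by any path in $P_1$. The resulting loop has exponent sum $\pm1$ in $b$, because $\alpha_1$ passes under $\alpha_2$ exactly once. We conclude:
\begin{enumerate}
\item[$(**)$] No path in $R_1$ joining its two boundary circles is homotopic in $N$ to a path in $P_1$.
\end{enumerate}
The same statements hold for $P_2$ and $R_2$, by symmetry.

\emph{Step 2: the construction.} By Lemma \ref{gluelem}(a) the manifold $E$ is aspherical. Write $E=A_1\cup (T\times[-1,1])\cup A_2$, so that
$$E\times D^2=(A_1\times D^2)\cup (T\times D^2\times[-1,1])\cup(A_2\times D^2).$$
In the interior of this manifold lie the two disjoint closed submanifolds
$$Z_i=(A_i\times\partial\alpha_i)\cup(T\times\alpha_i)\cong DA_i,\qquad i=1,2 .$$
A product neighbourhood $\alpha_i\times D^2$ of $\alpha_i$ gives a product neighbourhood $Z_i\times D^2$ of $Z_i$. Removing the interiors of these two neighbourhoods leaves
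$$C=(A_1\times P_1)\cup_{T\times P_1}(T\times N)\cup_{T\times P_2}(A_2\times P_2).$$
The boundary of $C$ is the disjoint union of $E\times S^1$, $Z_1\times S^1$ and $Z_2\times S^1$. Define
$$U=C\cup U_1\cup U_2,$$
where $U_i$ is glued to $C$ along $Z_i\times S^1$. Then $\partial U=E\times S^1$. As in (P1), there is a homology equivalence $U\to E\times D^2$ that is the identity on $C$.

If $C$ is a block, then Lemma \ref{gluelem}(a) shows that $U$ is aspherical and that $C$ is incompressible in $U$. Hence $U$ is a block, and so a plug for $E$.

\emph{Step 3: $C$ is a block.} The hypersurface $T\times P_i$ is incompressible in $A_i\times P_i$, and by Step 1 it is incompressible in $T\times N$. Two applications of Lemma \ref{gluelem}(a) show that $C$ is aspherical and that its three pieces are incompressible. The boundary of $C$ is aspherical, and we must show that it is incompressible.

Consider first a loop in $E\times S^1$ that is trivial in $C$. By projecting to $E$, we see that it is homotopic in $E\times S^1$ to a power of a circle $\{x\}\times S^1$. We may take $x$ in $A_1$ or in $A_2$. This circle is a boundary component of $\{x\}\times P_i$, so it has infinite order in $\pi_1(A_i\times P_i)$, and hence in $\pi_1(C)$. Therefore the power is zero.

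Next consider $Y=Z_1\times S^1$. We apply Lemma \ref{gluelem}(b) with
$$X_1=A_1\times P_1,\qquad X_2=(T\times N)\cup(A_2\times P_2),\qquad S=T\times P_1 .$$
Then $Y_1=A_1\times\partial R_1$, $Y_2=T\times R_1$ and $Y\cap S=T\times\partial R_1$. Each $Y_i$ is incompressible in $X_i$.

Suppose that a path in $Y_1$ with end points on $Y\cap S$ is homotopic in $X_1$ to a path in $S$. Then its projection to $A_1$ is homotopic to a path in $T$. As $Y_1$ is a product, the path itself is homotopic in $Y_1$ to a path in $T\times\partial R_1$.

Finally, consider a path in $Y_2$ with end points on $T\times\partial R_1$. If they lie over the same boundary circle of $R_1$, the path is homotopic in $Y_2$ to a path in $T\times\partial R_1$. If they lie over different circles, the path is not homotopic in $X_2$ to a path in $S$. Indeed, the projections to the second factors define a map $X_2\to N$ taking $S$ to $P_1$, and the image of such a homotopy would contradict $(**)$.

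Thus $(*)$ holds, and $Z_1\times S^1$ is incompressible in $C$. By symmetry so is $Z_2\times S^1$.
\end{proof}

\section{Homology 4-Spheres and 5-Spheres}\label{lowdim}

We now construct the manifolds of Theorem \ref{thm2}. Let $P$ be a pair of pants, and consider $P\times P$. Denote the boundary circles of the first factor by $a_0,a_1,a_2$, and those of the second by $b_0,b_1,b_2$. The boundary of $P\times P$ consists of the six faces $a_i\times P$ and $P\times b_j$, which meet along the nine tori $T_{ij}=a_i\times b_j$. All the faces and all the tori are incompressible in $P\times P$.

The reduced homology of $P\times P$ is free and lies in degrees $1$ and $2$. A basis of $H_1$ is $a_1,a_2,b_1,b_2$, and a basis of $H_2$ is $T_{11},T_{12},T_{21},T_{22}$.

For each of these last four tori choose a bicollar $T_{ij}\times[-1,1]$ in $\partial(P\times P)$, with $T_{ij}\times\{-1\}\subset a_i\times P$ and $T_{ij}\times\{1\}\subset P\times b_j$. Attach to it a copy of $K\times[-1,1]$ along $\partial K\times[-1,1]$, where $K$ is the plug of Example \ref{trefoil}. The identification of $\partial K$ with $T_{ij}$ matches the two circle factors according to the following table.
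$$\begin{array}{|c|c|c|}\hline
\text{torus}&\text{longitude of }K&\text{other factor}\\\hline\hline
T_{11}&a_1&b_1\\\hline
T_{21}&b_1&a_2\\\hline
T_{22}&a_2&b_2\\\hline
T_{12}&b_2&a_1\\\hline
\end{array}$$
Call the resulting $4$-manifold $W_0$. The cyclic pattern is the one familiar from Higman's group \cite{Hig51}.

\begin{lem}\label{W0lem}
The manifold $W_0$ is aspherical and acyclic. Its boundary is a union $A_1\cup_E A_2$ of two blocks along a disjoint union $E$ of tori. Both blocks are incompressible in $W_0$, and each of their components is diffeomorphic to $P\times S^1$ or to $K$.
\end{lem}

\begin{proof}
By Lemma \ref{gluelem}(a), the manifold $W_0$ is aspherical, and $P\times P$ and the four copies of $K\times[-1,1]$ are incompressible in it.

By excision, $H_*(W_0,P\times P)$ is the sum of four copies of $H_*(K,\partial K)$. The latter agrees with the homology of a solid torus relative to its boundary. So it is $\bbz$ in degrees $2$ and $3$ and zero otherwise. The boundaries of the two generators are the longitude and the fundamental class of $\partial K$.

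By the table, the connecting homomorphisms
$$H_2(W_0,P\times P)\to H_1(P\times P),\qquad H_3(W_0,P\times P)\to H_2(P\times P)$$
take bases to bases. Hence $W_0$ is acyclic.

The boundary of $W_0$ consists of the six faces, with the open bicollars removed, and the eight ends $K\times\{\pm1\}$. An end $K\times\{-1\}$ is glued to a face $a_i\times P$, and an end $K\times\{1\}$ is glued to a face $P\times b_j$. Along the other five tori $T_{ij}$ the faces are still glued to each other.

Let $A_1$ be the disjoint union of the three faces $a_i\times P$ and the four ends $K\times\{1\}$. Let $A_2$ be the disjoint union of the three faces $P\times b_j$ and the four ends $K\times\{-1\}$. These are blocks, and their common boundary $E$ consists of thirteen tori. Each of their components is incompressible in $P\times P$ or in a copy of $K\times[-1,1]$, and hence in $W_0$.
\end{proof}

Put $\Sigma=\partial W_0$. It bounds an acyclic manifold, so it is a homology $3$-sphere by Lefschetz duality. It is aspherical by Lemma \ref{gluelem}(a).

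By (P2), the manifold $S^1\times L$ is a plug for the torus. Use one copy for each component of $E$, and apply Proposition \ref{bdryprop} to $W_0$. We obtain an acyclic block $W$ with $\partial W=\Sigma$. This gives part (1) of Theorem \ref{thm2}.

Each component of $DA_1$ and of $DA_2$ is either $DP\times S^1$ or $DK$. The first has the plug $DP\times L$ by (P2), and the second has a plug by Example \ref{trefoil}. So Proposition \ref{claspprop} provides a plug $V$ for $\Sigma$. This gives part (2), and Theorem \ref{thm2} is established. \qed

\medskip

We record for later use that, as submanifolds of codimension zero,
\begin{equation}\label{contains}
S^1\times L\subset W\qquad\text{and}\qquad DP\times L\subset V .
\end{equation}
The double $DW$ is an aspherical homology $4$-sphere, obtained without a hyperbolic $4$-manifold. The union $(W\times S^1)\cup_{\Sigma\times S^1}V$ is an aspherical homology $5$-sphere. Both are special cases of the examples below.

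\section{Examples in Dimensions $4k-1$, $4k$ and $4k+1$}\label{highdim}

The powers of $W$ are aspherical and acyclic, but their boundaries are not incompressible. The results of Section \ref{gluing} allow us to correct this one factor at a time.

\begin{prop}\label{indprop}
For every $k\geq1$ there is an acyclic block $W_k$ of dimension $4k$ with the following properties.
\begin{enumerate}
\item The boundary $\Sigma_k=\partial W_k$ has a plug $V_k$.
\item $W_k$ contains a codimension zero submanifold $G\times L$ with $G$ closed.
\item If $k\geq2$, then $\Sigma_k$ also contains such a submanifold.
\end{enumerate}
\end{prop}

\begin{proof}
For $k=1$ take $W_1=W$ and $V_1=V$, and use (\ref{contains}). Suppose that $W_k$ and $V_k$ have been constructed. The manifold $X=W_k\times W$ is aspherical and acyclic, and $\partial X=A_1\cup_E A_2$ with
$$A_1=W_k\times\Sigma,\qquad A_2=\Sigma_k\times W,\qquad E=\Sigma_k\times\Sigma .$$
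Since $W_k$ and $W$ are blocks, $A_1$ and $A_2$ are blocks and are incompressible in $X$. By (P2), $\Sigma_k\times V$ is a plug for $E$. Proposition \ref{bdryprop} now gives an acyclic block $W_{k+1}$ that contains $\Sigma_k\times V$ and has boundary
$$\Sigma_{k+1}=(W_k\times\Sigma)\cup_{\Sigma_k\times\Sigma}(\Sigma_k\times W).$$

The doubles of the two halves of $\Sigma_{k+1}$ are $DW_k\times\Sigma$ and $\Sigma_k\times DW$. The manifolds $DW_k$ and $DW$ are closed and aspherical. So by (P2) these doubles have the plugs $DW_k\times V$ and $V_k\times DW$. Hence $\Sigma_{k+1}$ has a plug by Proposition \ref{claspprop}, which is (1).

By (\ref{contains}) we have
$$\Sigma_k\times DP\times L\subset W_{k+1}\qquad\text{and}\qquad\Sigma_k\times S^1\times L\subset\Sigma_{k+1}.$$
These inclusions give (2) and (3).
\end{proof}

\begin{exmp}[Dimension $4k-1$]\label{ex1}
The manifold $\Sigma_k$ is aspherical because it is the boundary of a block. It is a homology sphere because it bounds the acyclic manifold $W_k$.
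\end{exmp}

\begin{exmp}[Dimension $4k$]\label{ex2}
The double $DW_k$ is aspherical by Lemma \ref{gluelem}(a). It is a homology sphere because it bounds the acyclic manifold $W_k\times[0,1]$.
\end{exmp}

\begin{exmp}[Dimension $4k+1$]\label{ex3}
Glue the blocks $W_k\times S^1$ and $V_k$ along their common boundary $\Sigma_k\times S^1$. The result is aspherical by Lemma \ref{gluelem}(a). By (P1) it has the homology of
$$(W_k\times S^1)\cup(\Sigma_k\times D^2)=\partial(W_k\times D^2).$$
This is a homology sphere, since $W_k\times D^2$ is acyclic.
\end{exmp}

Now let $n\geq4$ with $n\not\equiv2\pmod 4$, and let $M$ be the $n$-dimensional manifold of Example \ref{ex1}, \ref{ex2} or \ref{ex3}. By parts (2) and (3) of Proposition \ref{indprop}, $M$ contains a codimension zero submanifold $G\times L$ with $G$ closed.

By Lemma \ref{Llem} there is a map $L\to K(\Gamma,1)$ that is onto on $\pi_1$ and null-homotopic on $\partial L$. After a homotopy it sends $\partial L$ to the base point. Compose it with the projection $G\times L\to L$, and extend it to the rest of $M$ by the constant map. This gives an epimorphism $\pi_1(M)\to\Gamma$.

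Finally, take for $\Gamma$ the free product of $r$ copies of the alternating group $A_5$. By Grushko's theorem, $\pi_1(M)$ then needs at least $r$ generators. As $r$ is arbitrary, infinitely many fundamental groups occur in each dimension. The proof of Theorem \ref{thm1} is complete. \qed

\begin{thebibliography}{Mye93}

\bibitem[BG06]{BG06} C.~P. Boyer and K.~Galicki, \emph{Einstein metrics on rational homology spheres}, J. Differential Geom. \textbf{74} (2006), 353--362.

\bibitem[Bri66]{Bri66} E.~Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem[Dav08]{Dav08} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DJ91]{DJ91} M.~W. Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. \textbf{34} (1991), 347--388.

\bibitem[Gro87]{Gro87} M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res. Inst. Publ., vol.~8, Springer, 1987, pp.~75--263.

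\bibitem[Hig51]{Hig51} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem[KT76]{KT76} D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[Kir97]{Kir97} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, pp.~35--473.

\bibitem[Luo88]{Luo88} F.~Luo, \emph{The existence of $K(\pi,1)$ $4$-manifolds which are rational homology $4$-spheres}, Proc. Amer. Math. Soc. \textbf{104} (1988), 1315--1321.

\bibitem[Mil68]{Mil68} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies, vol.~61, Princeton University Press, 1968.

\bibitem[Mil75]{Mil75} J.~Milnor, \emph{On the $3$-dimensional Brieskorn manifolds $M(p,q,r)$}, Knots, groups, and $3$-manifolds, Ann. of Math. Studies, vol.~84, Princeton University Press, 1975, pp.~175--225.

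\bibitem[Mye93]{Mye93} R.~Myers, \emph{Excellent $1$-manifolds in compact $3$-manifolds}, Topology Appl. \textbf{49} (1993), 115--127.

\bibitem[RT05]{RT05} J.~G. Ratcliffe and S.~T. Tschantz, \emph{Some examples of aspherical $4$-manifolds that are homology $4$-spheres}, Topology \textbf{44} (2005), 341--350.

\bibitem[SW79]{SW79} P.~Scott and C.~T.~C. Wall, \emph{Topological methods in group theory}, Homological group theory, London Math. Soc. Lecture Note Ser., vol.~36, Cambridge University Press, 1979, pp.~137--203.

\bibitem[Ser80]{Ser80} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Szc83]{Szc83} A.~Szczepa\'nski, \emph{Aspherical manifolds with the ${\mathbb Q}$-homology of a sphere}, Mathematika \textbf{30} (1983), 291--294.

\end{thebibliography}

\end{document}
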